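\documentclass[11pt,reqno]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{mainth}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\hs}{e}
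\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\wt}{wt}
\newcommand{\nvol}{\widehat{\vol}}

\begin{document}
\title{Minimizers of the Normalized Volume on Normal Excellent Schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every normal excellent singularity of positive local volume has a valuation of smallest normalized volume. This valuation is unique up to scaling, and it is quasimonomial if the residue field is perfect. The result holds in every characteristic, including mixed characteristic, and assumes neither a resolution of singularities nor a $\QQ$-Cartier canonical divisor.
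\end{abstract}

\maketitle

\section{Introduction}

Let $(R,\fm,k)$ be an excellent normal local domain of dimension $n\geq 2$ with a dualizing complex. Let $x$ be the closed point of $X=\Spec R$ and $\Delta$ an effective $\RR$-divisor on $X$. We call $x\in (X,\Delta)$ a \emph{singularity}. The ring $R$ need not contain a field, and $K_X+\Delta$ need not be $\RR$-Cartier.

Write $\Val_{X,x}$ for the space of real valuations centered at $x$. Each $v\in\Val_{X,x}$ has a volume $\vol(v)$ and a log discrepancy $A(v)=A_{X,\Delta}(v)$ (see Section \ref{prelim}). Following Li \cite{Li}, its \emph{normalized volume} is
\[
\nvol(v)\coloneqq A(v)^n\vol(v).
\]
We interpret this as $+\infty$ if $A(v)=+\infty$ and as $0$ if $A(v)\leq 0$. The infimum of $\nvol$ over $\Val_{X,x}$ is the \emph{local volume} $\nvol(x,X,\Delta)$. For complex pairs with $K_X+\Delta$ $\QQ$-Cartier, it is positive exactly at the klt points.

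\begin{conjecture}[\cite{Li}]\label{liconj}
At a klt point, $\nvol$ attains its infimum along a single ray of valuations, and these valuations are quasimonomial.
\end{conjecture}

The conjecture is known for varieties over an algebraically closed field of characteristic zero. Blum proved existence over uncountable fields, using generic limits of graded sequences of ideals \cite{Blum}. Xu removed the uncountability assumption and proved quasimonomiality, using the boundedness of complements \cite{Xu}. Uniqueness is due to Xu and Zhuang \cite{XZ1}, with a second proof by Blum, Liu and Qi \cite{BLQ}. Xu and Zhuang also showed that the graded ring of the minimizer is finitely generated \cite{XZ2}. These proofs rest on resolution of singularities, vanishing theorems and the minimal model program. We prove the following.

\begin{mainth}
Let $x\in(X,\Delta)$ be a singularity with $\nvol(x,X,\Delta)>0$.
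\begin{enumerate}
\item There is a valuation $v^\ast\in\Val_{X,x}$ that minimizes $\nvol$.
\item The minimizer is unique up to scaling. More precisely, if $A(v_i)=A(v^\ast)$ for all $i$ and $\nvol(v_i)\to\nvol(v^\ast)$, then $v_i(f)/v^\ast(f)\to1$ uniformly in $f\in\fm\setminus\{0\}$.
\item If $k$ is perfect, then $v^\ast$ is quasimonomial.
\end{enumerate}
\end{mainth}

The hypothesis holds if and only if every nonzero element of $\widehat R$ has positive log canonical threshold (Proposition \ref{positive}). By Remark \ref{examples}, the theorem therefore applies to
\begin{itemize}
\item BCM-regular pairs of mixed characteristic, in any dimension;
\item $F$-finite strongly $F$-regular rings, $\QQ$-Gorenstein or not;
\item klt pairs with a log resolution, such as all klt pairs of residue characteristic zero;
\item complete pairs that are klt in the sense of \cite[Section 7]{Blum}, where the log discrepancy is required to be positive on all real valuations.
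\end{itemize}

We leave three questions open. First, without a log resolution, we do not know whether positivity of the log discrepancy on divisors alone forces the local volume to be positive. Second, we do not prove (3) for imperfect $k$. Third, we do not extend the finite generation theorem of \cite{XZ2}.

Our main tool is a convexity property of the log discrepancy, which needs no positivity assumption.

\begin{theorem}\label{sum}
Assume $R$ is complete, and let $v_0,v_1\in\Val_{X,x}$ have finite log discrepancy. Then there is $w\in\Val_{X,x}$ such that
\[
w(f)\geq v_0(f)+v_1(f)\ \text{ for all }f\in R
\qquad\text{and}\qquad A(w)\leq A(v_0)+A(v_1).
\]
\end{theorem}

For klt varieties in characteristic zero, this is the convexity of the log canonical threshold along geodesics, which \cite{XZ1,BLQ} derive from the summation formula for multiplier ideals.

\medskip
\noindent{\bf Sketch of the proof of the main theorem.}
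Let $R$ be complete and $R^+$ its absolute integral closure. We define a set $\Psi$ of $R$-linear maps $R^+\to R$ and show that $A(v)$ is the least $a$ such that
\begin{equation}\label{bound}
v(\psi(g))\geq v(g)-a\qquad\text{for all }\psi\in\Psi\text{ and }g\in R^+.
\end{equation}
Such maps underlie the test ideals of \cite{MS,BMP,HLS}, and Canton defined log discrepancies in characteristic $p$ by a similar use of $p^{-e}$-linear maps \cite{Can}. We do not need any $\psi$ to be surjective.

The inequalities \eqref{bound} for $v_0$ and $v_1$ can be added. This gives a bound of the same kind for the filtration generated by $v_0+v_1$, and the Brian\c{c}on--Skoda theorem transfers it to the associated spectral norm. Since the maps $\psi$ are $R$-linear, the bound can then be localized at a single valuation. This proves Theorem \ref{sum}. Combined with the strict convexity of the volume, it shows that every minimizing sequence is Cauchy.

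For (3), suppose that the graded ring of $v^\ast$ has transcendence degree less than $n$. A dimension count then produces elements of small degree that vanish to high order at a generic point. We use them to lower the volume of $v^\ast$ at little cost in log discrepancy, contradicting minimality. A different counting argument appears in the recent proof of the Jonsson--Musta\c{t}\u{a} conjecture in characteristic zero \cite{BGM}.

\medskip
\noindent{\bf Structure of the Paper:}
Section \ref{prelim} contains the definitions. Section \ref{secplus} establishes the description \eqref{bound} of the log discrepancy, and Section \ref{secconvex} proves Theorem \ref{sum}. Existence and uniqueness are treated in Section \ref{secnormal} and the dimension count in Section \ref{secrank}. Section \ref{secmain} assembles the proof of the Main Theorem. Appendix \ref{app} shows that valuations of maximal rank are quasimonomial.

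\section{Preliminaries}\label{prelim}

\noindent{\bf Conventions}: We write $K=\Frac R$, fix an algebraic closure $\overline K$, and let $R^+$ be the integral closure of $R$ in $\overline K$. The $\fm$-adic order of $f\in R$ is $\ord(f)$. An inequality between valuations is meant to hold on all elements of $R$.

\subsection{Real Valuations}
A \emph{semivaluation} is a map $w\colon R\to[0,+\infty]$ with $w(0)=+\infty$, $w(1)=0$, $w(fg)=w(f)+w(g)$ and $w(f+g)\geq\min\{w(f),w(g)\}$. Semivaluations form a compact space under pointwise convergence. A \emph{valuation} is a semivaluation that is finite on $R\setminus\{0\}$. It extends to $K$, and it lies in $\Val_{X,x}$ if it is positive on $\fm$. We also write $\Val(R)$ for $\Val_{X,x}$.

For $g\in R^+$, let $w(g)$ be the least value of $g$ under an extension of $w$ to $R^+$. If $T^m+b_1T^{m-1}+\dots+b_m$ is the minimal polynomial of $g$, then $w(g)=\min_j w(b_j)/j$. Thus $w(g)$ is continuous in $w$. For valuations, the same applies to all $g\in\overline K$.

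For $v\in\Val(R)$, set $\fa_t(v)=\{f\in R\mid v(f)\geq t\}$. Let $\gr_vR$ be the associated graded ring, $\bar f$ the initial form of $f$, and $k_v$ the residue field of $v$. By the \emph{rank} $r(v)$ we mean the transcendence degree of $\gr_vR$ over $k$. It is the sum of the rational rank of $v$ and the transcendence degree of $k_v/k$, so algebraic extensions of $K$ do not change it. Abhyankar's inequality states that $r(v)\leq n$. If equality holds, the value group and the extension $k_v/k$ are finitely generated \cite{Abh}.

We will use Perron's algorithm \cite{Zar} in the following form. Start with a basis of positive elements of a finitely generated subgroup of $\RR$. By repeatedly subtracting a basis element from a larger one, we can reach a basis in which finitely many given positive elements have nonnegative coordinates.

\subsection{Divisorial and Quasimonomial Valuations}\label{divisorial}
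A valuation is \emph{divisorial} if it equals $c\cdot\ord_E$, where $c>0$ and $E$ is a prime divisor on a normal proper birational model of $X$. It is \emph{quasimonomial} if it is monomial in a regular system of parameters at a regular point of such a model.

If $E$ is centered at $x$, then $r(\ord_E)=n$. Hence there is a system of parameters $f_1,\dots,f_n$ of equal order along $E$ whose initial forms are algebraically independent. The divisor $E$ appears on the normalized blowup of $(f_1,\dots,f_n)$. Since $R$ is excellent, normalized blowups commute with completion, so $R$ and $\widehat R$ have the same divisors centered at $x$.

\subsection{Volumes}
For $v\in\Val(R)$, put $\ell_v(t)=\length(R/\fa_t(v))$. The \emph{volume} of $v$ is $\vol(v)=\lim_{t\to\infty}n!\,\ell_v(t)/t^n$. The limit exists by \cite[Theorem 1.1]{Cut}.

\begin{lemma}\label{drop}
If $w\geq v$ in $\Val(R)$ and $0\neq f\in\fm$, then $w(f)\vol(w)\leq v(f)\vol(v)$.
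\end{lemma}

\begin{proof}
The ideal $\fa_t(v)+fR$ has colength $\ell_v(t)-\ell_v(t-v(f))$. As $\fa_t(v)\subseteq\fa_t(w)$, we get
\[
\ell_w(t)-\ell_w(t-w(f))\leq\ell_v(t)-\ell_v(t-v(f)).
\]
Integrate over $[0,T]$, divide by $T^n/n!$, and let $T\to\infty$.
\end{proof}

\subsection{The Log Discrepancy of a Valuation}
Let $\omega_R$ be the canonical module and $\omega_K=\omega_R\otimes K$. For a prime divisor $E$ on a model $Y$, let $\omega_E\subset\omega_K$ be the stalk of $\omega_Y$ at the generic point of $E$. For $0\neq\theta\in\omega_K$, set
\[
\kappa_{c\cdot\ord_E}(\theta)\coloneqq c\,(1+\ord_E\theta)
\qquad\text{and}\qquad
\bar\kappa_v(\theta)\coloneqq\liminf_{w\to v}\kappa_w(\theta),
\]
where $w$ runs over the divisorial valuations in $\Val(R)$. Theorem \ref{compare} will show that $\bar\kappa=\kappa$ on divisorial valuations.

Now take $0\neq\theta\in\omega_R$ and put $K_X=\dv\theta$. The ideals
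\[
\fd_m\coloneqq\{b\in R\mid \dv b\geq m(K_X+\Delta)\}
\]
form a graded sequence, and we define
\[
A(v)\coloneqq\bar\kappa_v(\theta)-\inf_{m\geq1}\frac{v(\fd_m)}{m}.
\]
This function is homogeneous, lower semicontinuous and independent of $\theta$. If $K_X+\Delta$ is $\QQ$-Cartier, it is the lower semicontinuous envelope of the usual log discrepancy of divisors. In general, it is the supremum of the functions $A_{X,\Delta'}$ over all $\Delta'\geq\Delta$ with $K_X+\Delta'$ $\QQ$-Cartier, as in \cite{dFH}. For complex varieties we recover the definition of \cite{JM,BFFU}; see \cite[Appendix A]{BJ}.

\subsection{Noether Normalizations}
Let $R$ be complete and $x_1,\dots,x_n$ a system of parameters. In mixed characteristic $(0,p)$, we require $x_1=p$ and let $W\subset R$ be a Cohen ring. Otherwise we choose a coefficient field and let $W=k[[x_1]]$. Then $R$ is finite over the regular ring $S=W[[x_2,\dots,x_n]]$.

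\begin{lemma}\label{adapted}
Given $v\in\Val(R)$ of rank $r$, we can choose $S$ so that $K$ is separable over $\Frac S$ and $\bar x_1,\dots,\bar x_r$ are algebraically independent over $k$.
\end{lemma}

\begin{proof}
Choose $x_1,\dots,x_n\in\fm$ with $\bar x_1,\dots,\bar x_r$ independent, and with $x_1=p$ in mixed characteristic. Adding elements of a high power of $\fm$ does not change these initial forms. If $K$ has characteristic zero, we conclude by prime avoidance.

In characteristic $p$, the Cohen--Gabber theorem \cite{KS} gives a coefficient field and parameters $z_i$ such that $R$ is generically \'etale over $k[[z_1,\dots,z_n]]$. Adding $z_i^{pN+1}$ to $x_i$ for suitable indices $i$, with $N\gg0$, makes $\det(\partial x_i/\partial z_j)$ nonzero. Adding $p$-th powers then makes the $x_i$ a system of parameters without changing this determinant.
\end{proof}

We say that such an $S$ is \emph{adapted} to $v$. If $r=n$, then $v|_S$ is monomial in $x_1,\dots,x_n$.

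\section{Log Discrepancies and Absolute Integral Closures}\label{secplus}

In this section $R$ is complete.

\subsection{Linear Functionals}
We need two results from the literature.

\begin{theorem}\label{cited}
\leavevmode
\begin{enumerate}
\item Suppose $k$ has characteristic $p>0$, and let $B$ be the $p$-adic completion of $R^+$. Then $B$ is a balanced big Cohen--Macaulay $R$-algebra \cite{HH1,Bha}, \cite[Corollary 2.10]{BMP}. If $J\subset R$ is generated by $l$ elements, then $\overline{J^{N+l-1}}\subseteq J^NB$ for all $N\geq1$ \cite[Theorem 7.1]{HH2}, \cite[Corollary 5.1]{RS}; see also \cite{Hei}.
\item Suppose $k$ has characteristic $0$. If $Y\to X$ is a projective resolution and $L$ is a relatively nef line bundle, then $H^i(Y,\omega_Y\otimes L)=0$ for $i>0$ \cite{Mur}.
\end{enumerate}
\end{theorem}

Each $\phi\in\Hom_R(R^+,\omega_R)$ extends to a $K$-linear map $\overline K\to\omega_K$. For a divisor $E$ over $X$, consider the condition
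\begin{equation}\label{regular}
\phi(g)\in\omega_E\quad\text{whenever }g\in\overline K\text{ and }\ord_E(g)\geq0.
\end{equation}
If $k$ has positive characteristic, let $\Phi(R)=\Hom_R(R^+,\omega_R)$. Otherwise let $\Phi(R)$ consist of those $\phi$ that satisfy \eqref{regular} for all $E$. For $g\in\overline K$, we get an $R$-module
\[
\tau(g)=\tau_R(g)\coloneqq\{\phi(g)\mid\phi\in\Phi(R)\}.
\]

Let $R'\subset R^+$ be a normal ring finite over $R$, with fraction field $K'$. Then $\omega_{R'}=\Hom_R(R',\omega_R)$, and $\Tr\colon\omega_{K'}\to\omega_K$ denotes evaluation at $1$. Every $\phi$ factors as $\Tr\circ\phi'$ for a unique $R'$-linear map $\phi'\colon R^+\to\omega_{R'}$, namely $\phi'(g)(a)=\phi(ag)$.

\begin{proposition}\label{basic}
\leavevmode
\begin{enumerate}
\item The map $\phi\mapsto\phi'$ is a bijection $\Phi(R)\to\Phi(R')$. The set $\Phi(R)$ is stable under precomposition with $\Aut(\overline K/K)$ and with multiplication by elements of $R^+$.
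\item Every $\phi\in\Phi(R)$ satisfies \eqref{regular} if $E$ is a divisor on $X$ or is centered at $x$.
\item If $f_1,\dots,f_l\in R^+$ and $g\in R^+$ is integral over $(f_1,\dots,f_l)^{N+l}$, then for all $b\in\overline K$,
\[
\tau(bg)\subseteq\sum_{|\alpha|=N}\tau(bf^\alpha).
\]
\item If $R$ is regular, $0\neq h\in R$ and $N>\ord(h)$, then $\tau(h^{1/N})=\omega_R$.
\end{enumerate}
\end{proposition}

\begin{proof}
By duality for finite morphisms, \eqref{regular} holds for $E$ if and only if $\phi'(1)\in\omega_{E'}$ for every $R'$ and every $E'$ over $E$. It is enough to test sufficiently large $R'$. This gives (1).

In (2), we only need to treat positive residue characteristic and $E$ centered at $x$. Replacing $R$ by $R'$, it suffices to show that $\phi(1)\in\omega_E$. We follow Lipman and Teissier \cite{LT}. Let $E$ lie on the normalized blowup $Y$ of a parameter ideal $(f_1,\dots,f_n)$. By local duality, $H^0(Y,\omega_Y)\subseteq\omega_R=H^n_\fm(R)^\vee$ is the annihilator of the image of $H^{n-1}(Y,\cO_Y)$ in $H^n_\fm(R)$. This image consists of the \v{C}ech classes $[g/(f_1\cdots f_n)^N]$ with $g$ integral over $(f_1^N,\dots,f_n^N)^n$. These classes vanish in $H^n_\fm(B)$ by Theorem \ref{cited}. Since $\phi$ extends to $B$ by continuity, they are annihilated by $\phi(1)$.

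For (3), choose $R'$ over which $b$, $g$, the $f_i$ and the integral equation are defined, and let $J=(f_1,\dots,f_l)R'$. In positive residue characteristic, Theorem \ref{cited} gives $g=\sum_{|\alpha|=N}c_\alpha f^\alpha$ with $c_\alpha\in B$, and the maps $\phi(c_\alpha\,\cdot\,)$ lie in $\Phi(R)$. In characteristic zero, take a projective resolution $Y\to\Spec R'$ with $J\cO_Y=\cO_Y(-D)$. Theorem \ref{cited} and the Koszul argument for Skoda's theorem \cite[Section 9.6]{Laz} give
\[
g\,\phi'(1)\in H^0\bigl(Y,\omega_Y(-(N+l)D)\bigr)\subseteq J^N H^0(Y,\omega_Y).
\]
Each $\theta\in H^0(Y,\omega_Y)$ is the value at $1$ of an element of $\Phi(R')$, namely $\theta$ times the normalized trace $\overline K\to K'$. Now multiply by $b$ and apply $\Tr$.

For (4), identify $\omega_R$ with $R$. In positive residue characteristic, $B$ is faithfully flat over the regular ring $R$. Since $h\notin\fm^N$, we have $h^{1/N}\notin\fm B$. So the map $R\to B$ sending $1$ to $h^{1/N}$, tensored with the injective hull of $k$, is nonzero on the socle and hence injective. By Matlis duality, the map splits. In characteristic zero, let $\phi(g)$ be the normalized trace of $gh^{-1/N}$. Condition \eqref{regular} follows from the inequality $\ord_E(h)\leq A_X(\ord_E)\ord(h)$, valid on regular local schemes \cite[Section 5]{JM}.
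\end{proof}

By (1), the module $\tau(h^{1/N})$ does not depend on the choice of root. By (1) and (4), applied to a Noether normalization, $\Phi(R)\neq0$.

\subsection{Weights}
For $v\in\Val(R)$ and $\theta\in\omega_K$, define
\[
\wt_v(\theta)\coloneqq\sup\{v(g)\mid g\in\overline K,\ \theta\in\tau(g)\}\in\RR\cup\{+\infty\}.
\]
This is lower semicontinuous in $v$, and $\wt_v(a\theta)=v(a)+\wt_v(\theta)$ for $a\in K$. If $\theta$ generates $\omega_E$ and $\theta\in\tau(g)$, then $\ord_E(g)<1$ by \eqref{regular}. Hence $\wt_v\leq\kappa_v$ for divisorial $v$.

\begin{lemma}\label{trace}
Let $S\subseteq R$ be a finite extension of complete normal local domains, with $K$ separable over $F=\Frac S$ and field trace $\tr\colon K\to F$. Let $v_1,\dots,v_l$ be the extensions to $K$ of $u\in\Val(S)$.
\begin{enumerate}
\item We have $\tr\cdot\,\tau_S(g)\subseteq\sum_{g'}\tau_R(g')$, where $g'$ runs over the conjugates of $g$ over $F$. In particular, $\wt_{v_i}(\tr\cdot\,\theta)\geq\wt_u(\theta)$ for $\theta\in\omega_F$.
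\item For $\theta\in\omega_K$, we have $\wt_u(\Tr\theta)\geq\min_i\wt_{v_i}(\theta)$.
\item If $\wt_{v_1}$ is finite on $\omega_K\setminus\{0\}$ and $\eta>0$, then there is $\theta\in\omega_K$ with
\[
\wt_u(\Tr\theta)<\wt_{v_1}(\theta)+\eta
\qquad\text{and}\qquad
\wt_u(\Tr\theta)<\wt_{v_i}(\theta)\ \text{ for }i\geq2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Extend the $F$-embeddings of $K$ to automorphisms $\sigma_j$ of $\overline K$. For $\phi\in\Phi(S)$, the element $\sum_j(\phi\sigma_j)'(\sigma_j^{-1}g)$ of $\omega_K$ sends $a\in K$ to $\sum_j\phi(\sigma_j(a)g)=\tr(a)\phi(g)$.

(2) Suppose $\theta=\phi_i'(g_i)$ with $v_i(g_i)>t$ for each $i$. By weak approximation, we can write $1=\sum e_i$ in $K$ with $v_j(e_ig_i)>t$ for all $i,j$. Then $\Tr\theta=\sum\phi_i(e_ig_i)$ and $u(e_ig_i)>t$. Thus $\wt_u(\Tr\theta)>t$.

(3) Fix $0\neq\theta_0\in\omega_F$. The number $t=\wt_u(\theta_0)$ is finite by (1). Write $\theta_0=\phi(g)$ with $u(g)>t-\eta$. Let $L/F$ be a finite normal extension containing $K$ and $g$, and let $z_1,\dots,z_m$ be the extensions of $u$ to $L$. Write $1=\sum e_j$ in $L$ with $z_j(e_j)\geq0$ and $z_i(e_jg)>t$ for $i\neq j$.

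Since $\theta_0=\sum\phi(e_jg)$, some $j$ satisfies $\wt_u(\phi(e_jg))\leq t$. Choose $\sigma\in\Aut(\overline K/F)$ such that $z_j\circ\sigma$ extends $v_1$, and put $g_1=\sigma^{-1}(e_jg)$. Then $v_1(g_1)>t-\eta$ and $v_i(g_1)>t$ for $i\geq2$. Take $\theta=(\phi\sigma)'(g_1)$.
\end{proof}

The next lemma raises the rank of a valuation without raising its weight. It takes the place of the retraction to the dual complex of a log resolution.

\begin{lemma}\label{translate}
Let $S=W[[x_2,\dots,x_n]]$ and identify $\omega_S$ with $S$. Suppose that $u\in\Val(S)$ has rank $r<n$ and that $\bar x_1,\dots,\bar x_r$ are algebraically independent. Then $u$ is the limit of a sequence of valuations $u'\in\Val(S)$ with $r(u')>r$ and $\wt_{u'}(1)\leq\wt_u(1)$.
\end{lemma}

\begin{proof}
Let $\partial^{[m]}$ be the Hasse derivatives with respect to $x_n$. For $\rho>0$, put
\[
u_\rho(f)=\min_{m\geq0}\bigl(u(\partial^{[m]}f)+m\rho\bigr).
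\]
This is a valuation in $\Val(S)$, being the pullback of a Gauss valuation on $S[[z]]$ under $x_n\mapsto x_n+z$.

Let $F_0=\Frac W[[x_2,\dots,x_{n-1}]]$. Extend $u$ to $\overline{F_0}(x_n)$ and set $\rho_0=\sup_{b\in\overline{F_0}}u(x_n-b)>0$. The same formula defines $u_\rho$ on $\overline{F_0}[x_n]$, and
\[
u_\rho(x_n-b)=\min\{u(x_n-b),\rho\}.
\]
If $\rho<\rho_0$, choose $b$ with $u(x_n-b)\geq\rho$. Factoring polynomials shows that $u_\rho$ is the Gauss valuation giving $x_n-b$ weight $\rho$. Since $x_1,\dots,x_r\in F_0$, we get $r(u_\rho)>r$. As $\rho$ increases to $\rho_0$, the valuations $u_\rho$ converge to $u$ on polynomials in $x_n$, and hence on $S$ by truncation.

It remains to prove $\wt_{u_\rho}(1)\leq\wt_u(1)$ for a dense set of $\rho$. Take $\rho=\frac ij\,u(x_1)$, with $i,j$ positive integers and $j$ invertible in $k$. The extension $W'=W[\mu_j,x_1^{1/j}]$ is tame and Galois, so $\tr(c)=1$ for some $c\in W'$. Let $S'=S\otimes_WW'$. We claim that
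\[
\wt_w(\tr)=\wt_{w|_S}(1)\qquad\text{for all }w\in\Val(S').
\]
One inequality is Lemma \ref{trace}(1). For the other, apply Lemma \ref{trace}(2) to $c\cdot\tr$ and note that conjugate valuations give $\tr$ the same weight.

Now $\tr$ is an element of $W'$ times a generator of $\omega_{S'}$. So $\wt_w(\tr)$ is unchanged when $w$ is moved by a $W'$-automorphism of $S'$. Extend $u$ to $S'$, pull back by $x_n\mapsto x_n+\zeta x_1^{i/j}$ with $\zeta\in\mu_j$, and restrict to $S$. This gives a valuation $u^\zeta$ with $\wt_{u^\zeta}(1)=\wt_u(1)$.

By Taylor's formula, $u^\zeta(f)=u_\rho(f)$ unless the residue of $\zeta$ is a root of a certain nonzero polynomial of degree at most $u(f)/\rho$. Since $j$ can be enlarged without changing $\rho$, the valuation $u_\rho$ lies in the closure of the set of all $u^\zeta$. Lower semicontinuity finishes the proof.
\end{proof}

\begin{theorem}\label{compare}
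We have $\wt_v=\bar\kappa_v$ for all $v\in\Val(R)$, and $\wt_v=\kappa_v$ if $v$ is divisorial.
\end{theorem}

\begin{proof}
\emph{Monomial valuations.} Let $u$ be monomial on $S=W[[x_2,\dots,x_n]]$ with weights $c_i>0$. The ring $S'=S[x_1^{1/N},\dots,x_n^{1/N}]$ is regular, and some $S$-linear map $S'\to S$ sends $g=(x_1\cdots x_n)^{1-1/N}$ to $1$. By Proposition \ref{basic}(4), this map has the form $\phi'(1)$, so $1\in\tau_S(g)$. Letting $N\to\infty$ gives $\wt_u(1)\geq\sum c_i$. If the $c_i$ are commensurable, then $u$ is divisorial and $\kappa_u(1)=\sum c_i$, so $\wt_u=\kappa_u$.

From now on, let $S$ be adapted to $v=v_1$, let $u=v|_S$, and use the notation of Lemma \ref{trace}.

\emph{Divisorial valuations.} Suppose $v$ is divisorial. Scale so that $u=\ord_D$. By the first step, $\wt_u=\kappa_u$. The map $\Tr$ sends $\bigcap_{E\mid D}\omega_E$ into $\omega_D$. Hence, if $\kappa_{v_i}(\theta)>j$ for all $i$ and an integer $j$, then $\kappa_u(\Tr\theta)>j$. Since $\kappa_u$ takes integer values,
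\[
\min_i\kappa_{v_i}(\theta)\leq\kappa_u(\Tr\theta)=\wt_u(\Tr\theta).
\]
Take $\theta$ as in Lemma \ref{trace}(3). As $\wt_{v_i}\leq\kappa_{v_i}$, the minimum is attained at $i=1$. So $\kappa_v(\theta)<\wt_v(\theta)+\eta$. The difference $\kappa_v(\theta)-\wt_v(\theta)$ does not depend on $\theta$, so it is zero. By lower semicontinuity, $\wt\leq\bar\kappa$ on all of $\Val(R)$.

\emph{Arbitrary valuations.} We prove $\bar\kappa_v\leq\wt_v$ by descending induction on $r(v)$, and may assume $\wt_v$ is finite. There is a sequence $u_m\to u$ with $\limsup\wt_{u_m}(1)\leq\wt_u(1)$ whose terms are divisorial or of rank greater than $r(v)$. Indeed, if $r(v)=n$ we approximate the weights of the monomial valuation $u$ by rational numbers, and otherwise we use Lemma \ref{translate}.

Take $\theta$ as in Lemma \ref{trace}(3). By part (2) of that lemma, $u_m$ has an extension $w_m$ with $\wt_{w_m}(\theta)\leq\wt_{u_m}(\Tr\theta)$. Since $0\leq w_m(f)\leq u_m(\Nm f)$ for $f\in R$, a subnet of $(w_m)$ converges to an extension $v_i$ of $u$. Lower semicontinuity gives $\wt_{v_i}(\theta)\leq\wt_u(\Tr\theta)$, which forces $i=1$. We know that $\bar\kappa_{w_m}=\wt_{w_m}$, by the second step or by induction. Therefore
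\[
\bar\kappa_v(\theta)\leq\limsup_m\wt_{w_m}(\theta)\leq\wt_u(\Tr\theta)<\wt_v(\theta)+\eta.
\]
As $\eta$ is arbitrary, the proof is complete.
\end{proof}

\subsection{The Case of Pairs}\label{pairs}
Fix a complete regular local ring $S\subseteq R$ with residue field $k$ over which $R$ is finite and generically \'etale. Identify $\omega_R$ with $\Hom_S(R,S)$, and define $\fd_m$ using $\theta=\tr$. Fix a nonzero $d\in\fd_1\cap\fm$, which we call the \emph{test element}. Let $\Psi$ be the set of maps
\[
\psi(g)=\phi(b^{1/m}g)/\tr,\qquad\phi\in\Phi(R),\quad m\geq1,\quad 0\neq b\in\fd_m.
\]

\begin{proposition}\label{psi}
\leavevmode
\begin{enumerate}
\item Each $\psi\in\Psi$ maps $R^+$ into $R$.
\item For $v\in\Val(R)$ and $a\in\RR$, we have $A(v)\leq a$ if and only if \eqref{bound} holds.
\item There is a positive integer $C$ with the following property. If $0\neq f\in\fm$ and $N=C\ord(f)$, then $d=\psi(f^{1/N})$ for some $\psi\in\Psi$. Consequently, for all $v\in\Val(R)$,
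\begin{equation}\label{izumi}
v(f)\leq C\bigl(A(v)+v(d)\bigr)\ord(f).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
For $g\in R^+$ and a prime divisor $E$ on $X$, we have $\ord_E(b^{1/m}g)\geq\ord_E(\tr)$. So $\ord_E\psi(g)\geq0$ by \eqref{regular}, and (1) follows from normality.

For fixed $b$ and $m$, the supremum of $v(g)-v(\psi(g))$ over all $\phi$ and nonzero $g$ equals $\wt_v(\tr)-v(b)/m$. Thus (2) follows from Theorem \ref{compare}.

For (3), let $h=\Nm(f)\in S$, which is a multiple of $f$. By Rees's version of Izumi's theorem \cite{Rees}, each divisorial valuation centered at $x$ is bounded by a multiple of $\ord$. We apply this to the extensions of the order valuation of $S$ and get $C$, independent of $f$, with $\ord_S(h)<C\ord(f)=N$. Proposition \ref{basic}(4) and Lemma \ref{trace}(1) give
\[
\tr\in\tau_R(h^{1/N})\subseteq\tau_R(f^{1/N}).
\]
Write $\tr=\phi(f^{1/N})$ and take $\psi(g)=\phi(dg)/\tr$. Inequality \eqref{izumi} now follows from (2).
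\end{proof}

\section{Convexity of the Log Discrepancy}\label{secconvex}

We keep the setting of Section \ref{pairs}. Let $\Sigma$ be a submonoid of $(R\setminus\{0\})\times\RR_{\geq0}$, with the first factor multiplicative and the second additive. Define ideals $\cF^t$ and a compact set $\cM$ of semivaluations by
\[
\cF^t=\bigl(f\mid(f,s)\in\Sigma\text{ for some }s\geq t\bigr),\qquad
\cM=\{w\mid w(f)\geq s\text{ for all }(f,s)\in\Sigma\}.
\]
If $(f,s)\in\Sigma$ and $N\geq1$, we call $f^{1/N}\in R^+$ a \emph{root of level} $s/N$. A product of roots is a root, and the levels add.

\begin{proposition}\label{key}
Let $a\in\RR$, and assume the following.
\begin{enumerate}
\item We have $\fm\subseteq\cF^t$ for some $t>0$.
\item For all $\psi\in\Psi$, all $t$ and all roots $y$ of level $t$, we have $\psi(y)\in\cF^{t-a}$.
\item Some $w_0\in\cM$ satisfies $w_0(d)<\infty$.
\end{enumerate}
Let $h\in R$ with $w_0(h)<\infty$, and let $\eta>0$. Then there is $w\in\cM\cap\Val(R)$ with $A(w)\leq a$ and $w(h)\leq w_0(h)+\eta$.
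\end{proposition}

\begin{proof}
Call a nonempty closed set $Z\subseteq\cM$ \emph{good} if
\[
\min_{w\in Z}w(\psi(g))\geq\min_{w\in Z}w(g)-a\qquad\text{for all }\psi\in\Psi\text{ and }g\in R^+.
\]

\noindent{\bf Claim 1:} The set $\cM$ is good.

Since $\psi(g\,\cdot\,)\in\Psi$ and $1$ is a root of level $0$, we have $\psi(g)\in\cF^{-a}$. This settles the case $\min_\cM w(g)=0$.

Otherwise, take $0<t<\min_\cM w(g)$. The coefficients $b_j$ of the minimal polynomial of $g$ satisfy $\min_\cM w(b_j)>jt$. The spectral radius formula \cite[Theorem 1.3.1]{Ber}, for the seminorm defined by $\cF$, states that
\[
\min_{w\in\cM}w(b)=\lim_{M\to\infty}\frac1M\sup\{s\mid b^M\in\cF^s\}\qquad(b\in R).
\]
Thus $b_j^M\in\cF^{Mjt}$ for large $M$. It follows that $g$ is integral over an ideal generated by finitely many roots $y_1,\dots,y_l$ of level at least $t$.

For $N>l$, the element $g$ is then integral over $(y_1^{1/N},\dots,y_l^{1/N})^N$. By Proposition \ref{basic}(3) and assumption (2), there are $\psi_\alpha\in\Psi$ with
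\[
\psi(g)=\sum_{|\alpha|=N-l}\psi_\alpha(y^{\alpha/N})\in\cF^{(1-l/N)t-a}.
\]
Letting $N\to\infty$ gives $w(\psi(g))\geq t-a$ for all $w\in\cM$, which proves the claim.

\medskip
\noindent{\bf Claim 2:} Let $Z$ be good and $b\in R$. If $\mu=\min_Zw(b)$ is finite, then $Z_b=\{w\in Z\mid w(b)=\mu\}$ is good.

By compactness, every $g\in R^+$ satisfies
\[
\min_{Z_b}w(g)=\lim_{N\to\infty}\Bigl(\min_Zw(b^Ng)-N\mu\Bigr).
\]
The claim follows because $\psi(b^Ng)=b^N\psi(g)$.

\medskip
We finish as in the construction of a Shilov boundary. The intersection of a chain of good sets is good, again by compactness. Choose $N\geq1$ with $w_0(d)\leq N\eta$ and put $b=h^Nd$. By Zorn's lemma, $\cM_b$ contains a minimal good set $Z$. By Claim 2, every function $w\mapsto w(f)$ is constant on $Z$. So $Z$ is a single point $w$, and $w$ satisfies \eqref{bound}.

Since $w(b)\leq w_0(b)$, we have $w(d)<\infty$ and $w(h)\leq w_0(h)+\eta$. Proposition \ref{psi}(3) and \eqref{bound} give $w(f)\leq C(a+w(d))\ord(f)$ for nonzero $f\in\fm$, so $w$ is a valuation. It is centered at $x$ by assumption (1), and $A(w)\leq a$ by Proposition \ref{psi}(2).
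\end{proof}

\begin{proof}[Proof of Theorem \ref{sum}]
Apply Proposition \ref{key} with $\Sigma=\{(f,v_0(f)+v_1(f))\mid f\neq0\}$, $a=A(v_0)+A(v_1)$ and $h=1$. Assumption (2) is the sum of the inequalities \eqref{bound} for $v_0$ and $v_1$. By \eqref{izumi}, a large multiple of $v_0$ serves as $w_0$.
\end{proof}

The following variant will be used in Section \ref{secrank}.

\begin{proposition}\label{perturb}
Let $v\in\Val(R)$ with $A(v)<\infty$, let $h_1,\dots,h_q,g\in R$ be nonzero, and let $\epsilon>0$. Suppose that a semivaluation $w_0\geq v$ is finite on $g$ and $d$ and satisfies $w_0(h_i)\geq v(h_i)+\epsilon$ for all $i$. Then there is $w\geq v$ in $\Val(R)$ with
\[
w(h_i)\geq v(h_i)+\epsilon\ \text{ for all }i,\qquad w(g)\leq w_0(g)+\epsilon,\qquad A(w)\leq A(v)+q\epsilon.
\]
\end{proposition}

\begin{proof}
Let $\Sigma$ consist of the pairs $(fh^\alpha,\,v(fh^\alpha)+\epsilon|\alpha|)$ with $0\neq f\in R$ and $\alpha\in\ZZ_{\geq0}^q$. Then $w_0\in\cM$. Consider a root $y=(fh^\alpha)^{1/N}$, of level $t=v(y)+\epsilon|\alpha|/N$. Write $y=h^\beta y'$ with $\beta=\lfloor\alpha/N\rfloor$ and $y'\in R^+$. Then $\psi(y)=h^\beta\psi(y')$, where $\psi(y')\in R$. Moreover, $v(\psi(y))\geq v(y)-A(v)$ and $|\beta|\geq|\alpha|/N-q$. Hence $\psi(y)\in\cF^{t-A(v)-q\epsilon}$, and Proposition \ref{key} applies.
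\end{proof}

\section{Normalized Volumes}\label{secnormal}

We abbreviate the local volume to $V(R)$.

\subsection{Existence and Uniqueness}
The next lemma is a quantitative form of the strict convexity of the volume. The use of the joint distribution of two filtrations follows \cite{BLQ}.

\begin{lemma}\label{strict}
For $\delta>0$ there is $c=c(n,\delta)>0$ with the following property. Let $R$ be complete, and let $v_0,v_1,w\in\Val(R)$ satisfy $A(v_0),A(v_1)<\infty$ and $w\geq\frac12(v_0+v_1)$. If $v_1(f)\geq(1+\delta)v_0(f)$ for some nonzero $f\in\fm$, then
\[
\vol(v_0)+\vol(v_1)-2\vol(w)\geq c\vol(v_0).
\]
\end{lemma}

\begin{proof}
By \eqref{izumi}, both $v_0$ and $v_1$ define the $\fm$-adic topology. Let $\ell_{a,b}$ be the length of
\[
\frac{\fa_a(v_0)\cap\fa_b(v_1)}{\fa_{>a}(v_0)\cap\fa_b(v_1)+\fa_a(v_0)\cap\fa_{>b}(v_1)}.
\]
These modules are the graded pieces of either filtration refined by the other. The numerator lies in $\fa_t(w)$ when $a+b\geq2t$. Therefore
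\[
\ell_{v_0}(t)=\sum_{a<t}\ell_{a,b},\qquad
\ell_{v_1}(t)=\sum_{b<t}\ell_{a,b},\qquad
\ell_w(t)\leq\sum_{a+b<2t}\ell_{a,b}.
\]
Put $Z_v(T)=\frac1T\int_0^\infty e^{-t/T}\ell_v(t)\,dt$. Then $Z_v(T)/T^n\to\vol(v)$ as $T\to\infty$, and
\begin{equation}\label{square}
Z_{v_0}(T)+Z_{v_1}(T)-2Z_w(T)\geq\sum_{a,b}\ell_{a,b}\bigl(e^{-a/2T}-e^{-b/2T}\bigr)^2.
\end{equation}

Take $T=v_0(f^j)$. Multiplication by $f^j$ embeds $R/\fa_{\delta T/2}(v_0)$ in the image of $\fa_{(1+\delta)T}(v_1)$ in $R/\fa_{(1+\delta/2)T}(v_0)$. So the $\ell_{a,b}$ with $a<(1+\delta/2)T$ and $b\geq(1+\delta)T$ add up to at least $\ell_{v_0}(\delta T/2)$. Dividing \eqref{square} by $T^n$ and letting $j\to\infty$ proves the lemma with
\[
c=\frac{(\delta/2)^n}{n!}\bigl(e^{-(2+\delta)/4}-e^{-(1+\delta)/2}\bigr)^2.\qedhere
\]
\end{proof}

\begin{proposition}\label{exist}
Parts (1) and (2) of the Main Theorem hold when $R$ is complete. Moreover, if $A(v^\ast)=1$, then
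\begin{equation}\label{alpha}
v\leq nA(v)\,v^\ast\qquad\text{for all }v\in\Val(R)\text{ with }A(v)<\infty.
\end{equation}
\end{proposition}

\begin{proof}
Let $V=V(R)>0$, and take any sequence with $A(v_i)=1$ and $\vol(v_i)\to V$. Theorem \ref{sum} gives $w_{ij}\geq\frac12(v_i+v_j)$ with $A(w_{ij})\leq1$, and hence $\vol(w_{ij})\geq V$. By Lemma \ref{strict}, for each $\delta>0$ we have $v_j\leq(1+\delta)v_i$ for all large $i$ and $j$.

Thus the $v_i$ converge to some $v^\ast\in\Val(R)$, and $v_i/v^\ast\to1$ uniformly on $\fm\setminus\{0\}$. It follows that $\vol(v^\ast)=V$. Lower semicontinuity gives $A(v^\ast)\leq1$, so $v^\ast$ is a minimizer and $A(v^\ast)=1$. Interleaving two such sequences shows that they have the same limit. This proves (2).

For \eqref{alpha}, let $t>0$ and take $w\geq v^\ast+tv$ with $A(w)\leq1+tA(v)$. For $0\neq f\in\fm$, Lemma \ref{drop} gives
\[
V\leq\nvol(w)\leq(1+tA(v))^n\,\frac{v^\ast(f)}{v^\ast(f)+tv(f)}\,V.
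\]
Now let $t\to0$.
\end{proof}

\subsection{Positivity of the Local Volume}
Here $R$ need not be complete. We give $\widehat R$ the pullback of $\Delta$.

\begin{proposition}\label{positive}
The following are equivalent.
\begin{enumerate}
\item $V(R)>0$.
\item $V(\widehat R)>0$.
\item For each nonzero $f\in\widehat R$ there is $\epsilon>0$ such that $A(v)\geq\epsilon v(f)$ for all $v\in\Val(\widehat R)$.
\item The condition in (3) holds for the test element of $\widehat R$.
\end{enumerate}
If they hold, restriction identifies the valuations of finite log discrepancy in $\Val(\widehat R)$ and $\Val(R)$. It preserves log discrepancies and graded rings.
\end{proposition}

\begin{proof}
Inequality \eqref{alpha} shows that (2) implies (3), which implies (4). Given (4), inequality \eqref{izumi} becomes
\begin{equation}\label{izumi2}
v(f)\leq C'A(v)\ord(f)
\end{equation}
for nonzero $f\in\fm\widehat R$, with $C'$ independent of $v$ and $f$. As in \cite{Li}, this gives $\nvol(v)\geq\hs(\fm)/C'^n$, where $\hs$ is the Hilbert--Samuel multiplicity. So (2) holds.

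Each $v\in\Val(R)$ extends by $\fm$-adic continuity to a semivaluation $\hat v$ on $\widehat R$ with the same graded ring. The map $v\mapsto\hat v$ is a homeomorphism onto its image, and the image contains $\Val(\widehat R)$. If $\hat v$ is a valuation, then $A(\hat v)=A(v)$ by Section \ref{divisorial}, since canonical sheaves and the ideals $\fd_m$ commute with completion. It therefore suffices to show, assuming either (1) or (2), that $\hat v$ is a valuation whenever $A(v)<\infty$.

If $\hat v(f)=\infty$ for some $f\neq0$, then $\ell_v(t)=O(t^{n-1})$. So $\nvol(v)=0$, which (1) excludes. Under (2), note that $v$ is a limit of divisorial valuations whose log discrepancies are bounded above, because $A\leq\bar\kappa(\theta)$. The bound \eqref{izumi2} for these valuations passes to $\hat v$.
\end{proof}

\begin{remark}\label{examples}
Suppose $K_X+\Delta$ is $\QQ$-Cartier. By the definition of $A$, it is then enough to check (3) or (4) on divisorial valuations. We do so for the classes listed in the introduction.

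Strongly $F$-regular pairs and BCM-regular pairs are klt, and they keep their defining property when a small multiple of a Cartier divisor is added to the boundary \cite{HW}, \cite[Section 6]{MS}. Applying this on $\widehat R$ gives (3).

If $(X,\Delta)$ is klt and has a log resolution, let $Y$ be its base change to $\widehat R$. Then $A\geq\epsilon A_Y$ on divisors for some $\epsilon>0$, while $\ord_E(f)\leq A_Y(\ord_E)\max_{y\in Y}\ord_y(f)$. This gives (3).

Let $R$ be complete and suppose (4) fails. There are divisorial valuations $v_i$ with $v_i(d)=1$ and $A(v_i)\leq1/i$. By \eqref{izumi}, they accumulate at a nontrivial valuation with center on $X$. The lower semicontinuous envelope of the log discrepancy is at most $0$ there, so the pair is not klt in the valuative sense.

Finally, $A_{X,\Delta}\geq A_{X,\Delta'}$ whenever $\Delta\leq\Delta'$. So an arbitrary pair has positive local volume if some larger boundary falls under one of these cases. Every $F$-finite strongly $F$-regular local ring has such a boundary \cite{SS}.
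\end{remark}

\section{The Rank of the Minimizer}\label{secrank}

In this section $R$ is complete, $V(R)>0$, and minimizers are scaled to have log discrepancy $1$.

\subsection{Smooth Base Change}
Let $R'$ be the completion of one of the following local $R$-algebras $P$:
\begin{enumerate}
\item[(a)] the localization of $R[t_1,\dots,t_e]$ at $\fm R[t_1,\dots,t_e]$;
\item[(b)] a finite \'etale Galois extension of $R$;
\item[(c)] the localization of $R[s_1,\dots,s_\rho]$ at $(\fm,s_1,\dots,s_\rho)$.
\end{enumerate}
In (a) and (b) we put $\rho=0$. We pull back $\Delta$ to $R'$. The module $\omega_R$ and the ideals $\fd_m$ commute with this base change. Performing the same operation on $S$ shows that $d$ serves as the test element of $R'$.

\begin{lemma}\label{basechange}
\leavevmode
\begin{enumerate}
\item Every $w\in\Val(R')$ satisfies $A(w)\geq A(w|_R)+\sum w(s_j)$.
\item Let $v\in\Val(R)$ with $A(v)<\infty$. In cases (a) and (b), $v$ has an extension $v'\in\Val(R')$ with $A(v')\leq A(v)$. In case (c), the Gauss extension $v'$ with weights $v'(s_j)=\gamma_j>0$ satisfies $A(v')\leq A(v)+\sum\gamma_j$.
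\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to prove these inequalities for $\bar\kappa(\theta)$ in place of $A$.

For (1), we may assume that $w$ is divisorial. Then $w|_R=c\cdot\ord_E$ is divisorial, by a count of residual transcendence degrees. Let $\cO_E$ be its valuation ring and $\pi$ a uniformizer. The valuation $w$ has a center on the regular scheme $\Spec(P\otimes_R\cO_E)$. The divisor $\pi s_1\cdots s_\rho=0$ has simple normal crossings there, so it is log canonical. This is the required inequality.

Equality holds for the components of $\pi=0$ in cases (a) and (b), and for monomial valuations in $\pi,s_1,\dots,s_\rho$ with commensurable weights in case (c). For (2), choose divisorial valuations converging to $v$ along which $\kappa(\theta)$ tends to $\bar\kappa_v(\theta)$, and extend them in this way. In cases (a) and (b), the extensions accumulate at a valuation by \eqref{izumi}. In case (c), they converge to $v'$ if the weights of $s_j$ tend to $\gamma_j$.
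\end{proof}

We now use uniqueness to descend minimizers, as is done in other settings in \cite{XZ1,TT}.

\begin{lemma}\label{descent}
In cases (a) and (b), we have $V(R')=V(R)$, and the minimizer $w$ of $R'$ satisfies $\fa_t(w)=\fa_t(v^\ast)R'$ for all $t$.
\end{lemma}

\begin{proof}
Lemma \ref{basechange}(1) and Proposition \ref{positive} give $V(R')>0$, so $w$ exists. Extension of ideals from $R$ to $R'$ preserves colengths, so Lemma \ref{basechange}(2) gives $V(R')\leq V(R)$.

Let $k'$ be the residue field of $R'$ and $H=\Aut(R'/R)$. Assume first that $e\neq1$ in case (a). Then $(k')^H=k$; in case (a), use the automorphisms $t_i\mapsto t_i+t_j^N$ with $i\neq j$. By uniqueness, $I=\fa_t(w)$ is $H$-stable.

Put $J=I\cap R$ and suppose $I\neq JR'$. Then $I/JR'$ meets the socle $\soc(R/J)\otimes_kk'$ of $R'/JR'$ in a nonzero $H$-stable subspace. Since $(k')^H=k$, such a subspace is defined over $k$. This contradicts $I\cap R=J$.

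So $\fa_t(w)=\fa_t(w|_R)R'$, and $\vol(w|_R)=\vol(w)\leq V(R)$. As $A(w|_R)\leq1$, we conclude that $w|_R=v^\ast$ and $V(R')=V(R)$.

If $e=1$, adjoin a second variable to get $R''$. Then $V(R)=V(R'')\leq V(R')\leq V(R)$. The minimizer of $R''$ restricts to a valuation of $R'$ with ideals $\fa_t(v^\ast)R'$ and log discrepancy at most $1$. This restriction is therefore $w$.
\end{proof}

\subsection{Counting Jets}

\begin{theorem}\label{rank}
Assume $k$ is perfect, and let $r=r(v^\ast)$. Then
\[
\ell_{v^\ast}(D)\leq(nrD+2)^r\qquad\text{for all }D>0.
\]
Since $\vol(v^\ast)>0$, it follows that $r=n$.
\end{theorem}

\begin{proof}
Write $v=v^\ast$, $G=\gr_vR$, $\ell=\ell_v(D)$ and $N=\lfloor nrD\rfloor+2$. Suppose that $\ell>N^r$. We will contradict the minimality of $v$.

\medskip
\noindent{\bf Step 1: A generic point.}
Choose $f_1,\dots,f_\ell\in R$ whose initial forms are a $k$-basis of $G_{<D}$, and put $\lambda_i=v(f_i)$. By Perron's algorithm, the group generated by the $\lambda_i$ has a basis $\gamma_1,\dots,\gamma_\rho>0$ in which every $|\lambda_i-\lambda_j|$ has nonnegative coordinates. Pick $y_j\in K$ with $v(y_j)=\gamma_j$. For $\lambda=\sum m_j\gamma_j$ we write $y^\lambda=\prod y_j^{m_j}$, and similarly for other $\rho$-tuples.

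Let $u_i\in k_v$ be the residue of $f_i/y^{\lambda_i}$, and let $k_0=k(u_1,\dots,u_\ell)$. Since $k$ is perfect, there are $\beta_1,\dots,\beta_e\in K$ of value zero whose residues $\bar\beta_i$ form a separating transcendence basis of $k_0/k$. Note that $q\coloneqq e+\rho\leq r$. Choose a finite Galois extension $k_1$ of $k(t_1,\dots,t_e)$ with a $k$-embedding $\iota\colon k_1\to\overline{k_v}$ such that $\iota(t_i)=\bar\beta_i$ and $\iota(k_1)\supseteq k_0$.

Apply operations (a) and (b) to obtain a ring $R_1$ with residue field $k_1$. By Lemma \ref{descent}, its minimizer $v_1$ has ideals $\fa_t(v)R_1$. Let $R'=R_1[[s_1,\dots,s_\rho]]$, and let $v'$ be the Gauss extension of $v_1$ with weights $\gamma_j$. Then
\[
G'\coloneqq\gr_{v'}R'=(G\otimes_kk_1)[s_1,\dots,s_\rho]
\qquad\text{and}\qquad A(v')\leq1+\sum\gamma_j.
\]

Let $\Omega$ be a completed algebraic closure of the valued field $(K,v)$. By completeness and Hensel's lemma, there is a local $R$-algebra map $R'\to\cO_\Omega$ that induces $\iota$ and sends $t_i\mapsto\beta_i$ and $s_j\mapsto y_j$. It defines a semivaluation $w_0\geq v'$ on $R'$ with $w_0(d)=v(d)<\infty$. It also defines a graded homomorphism $\ev\colon G'\to\gr\Omega$.

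Write each $\beta_i$ and each $y_j$ as a fraction $a/b$ with $a,b\in R$. Let $h_1,\dots,h_q\in R'$ be the corresponding elements $bt_i-a$ and $bs_j-a$. Then $w_0(h_i)=\infty$ for all $i$.

\medskip
\noindent{\bf Step 2: An element of high multiplicity.}
Localize $G'$ at the $s_j$ and at the nonzero homogeneous elements of $G$. The map $\ev$ extends to this localization, which contains
\[
Q=(k_0\otimes_kk_1)[z_1^{\pm1},\dots,z_\rho^{\pm1}],\qquad z_j=s_j/\bar y_j.
\]
The kernel $\fp$ of $\ev|_Q$ is a maximal ideal with residue field $k_1$. Since $k_0/k(\bar\beta_1,\dots,\bar\beta_e)$ is separable, $\fp Q_\fp$ is generated by the $q$ elements $t_i-\bar\beta_i$ and $z_j-1$. Therefore
\[
\dim_{k_1}Q_\fp/\fp^NQ_\fp\leq N^q<\ell.
\]
So there are $c_i\in k_1$, not all zero, with $\sum c_iu_iz^{-\lambda_i}\in\fp^NQ_\fp$. Let $\lambda$ be the largest $\lambda_i$ with $c_i\neq0$. We have $0<\lambda<D$, since for $\lambda=0$ the sum would be a nonzero constant.

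Lift the nonzero $c_i$ to $R_1$ and set
\[
h=\sum_{c_i\neq0}c_if_is^{\lambda-\lambda_i}\in R',\qquad f=h|_{s=0}\in R_1.
\]
Then $v'(h)=v_1(f)=\lambda$ and $\bar h=s^\lambda\sum c_iu_iz^{-\lambda_i}$. Up to units of the localization, the $\bar h_i$ are the above generators of $\fp Q_\fp$. Clearing denominators, we find $g\in R'$ with
\[
\ev(\bar g)\neq0\qquad\text{and}\qquad\bar g\,\bar h\in(\bar h_1,\dots,\bar h_q)^NG'.
\]
The first condition says that $w_0(g)=v'(g)$. The second lifts to an identity
\begin{equation}\label{lift}
gh=\sum_{|\alpha|=N}b_\alpha h_1^{\alpha_1}\cdots h_q^{\alpha_q}+b'
\end{equation}
in $R'$, where each term of the sum has $v'$-value at least $v'(gh)$, and $v'(b')>v'(gh)$.

\medskip
\noindent{\bf Step 3: Perturbing the valuation.}
Take $\epsilon>0$ with $N\epsilon\leq v'(b')-v'(gh)$. Proposition \ref{perturb} gives $w\geq v'$ in $\Val(R')$ with
\[
w(h_i)\geq v'(h_i)+\epsilon,\qquad w(g)\leq v'(g)+\epsilon,\qquad A(w)\leq1+\sum\gamma_j+r\epsilon.
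\]
By \eqref{lift}, we have $w(gh)\geq v'(gh)+N\epsilon$. Hence $w(h)\geq\lambda+(N-1)\epsilon$.

Next we remove the variables $s_j$. Let $L=\lambda+N\epsilon$. Apply Proposition \ref{perturb} to $w$ and $s_1,\dots,s_\rho$, with $L$ in place of $\epsilon$ and a large multiple of $w$ in place of $w_0$. This gives $w'\geq w$ with $w'(s_j)\geq\gamma_j+L$ and $A(w')\leq A(w)+\rho L$.

Let $u=w'|_{R_1}$, so that $u\geq v_1$. Lemma \ref{basechange}(1) gives
\[
A(u)\leq A(w')-\sum w'(s_j)\leq1+r\epsilon.
\]
Since $h-f\in(s_1,\dots,s_\rho)$, we also have $u(f)\geq\min\{w(h),L\}\geq\lambda+(N-1)\epsilon$. By Lemma \ref{drop},
\[
V(R_1)\leq\nvol(u)\leq(1+r\epsilon)^n\,\frac{\lambda}{\lambda+(N-1)\epsilon}\,V(R_1).
\]
Letting $\epsilon\to0$ yields $N-1\leq nr\lambda<nrD$. This contradicts the choice of $N$.
\end{proof}

\section{Proof of the Main Theorem}\label{secmain}

\begin{proof}[Proof of the Main Theorem]
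By Proposition \ref{positive}, the completion $\widehat R$ has positive local volume, and restriction identifies the valuations of finite normalized volume on $\widehat R$ and on $R$. It preserves log discrepancy, volume and rank. So (1) and (2) follow from Proposition \ref{exist}. If $k$ is perfect, Theorem \ref{rank} gives $r(v^\ast)=n$. Then $v^\ast$ is quasimonomial by Proposition \ref{monomial} below.
\end{proof}

\appendix

\section{Valuations of Maximal Rank}\label{app}

For function fields over a field, the following statement is known from \cite{KK,Tem,Cut2}. We include a proof that covers mixed characteristic. Like the argument in \cite[Section 5]{Tem}, it uses only toric blowups and normalization.

\begin{proposition}\label{monomial}
If $v\in\Val(R)$ and $r(v)=n$, then $v$ is quasimonomial.
\end{proposition}

\begin{proof}
Let $\rho$ be the rational rank of $v$. The value group and $k_v/k$ are finitely generated. So $v$ dominates a local ring $T$ of a normal model that has residue field $k_v$ and contains nonunits $y_1,\dots,y_\rho$ whose values are a basis of the value group. The dimension formula gives $\dim T=\rho$. After adding elements of a high power of $\fm_T$ to the $y_i$, we may assume that $y$ is a system of parameters. If $\rho=1$ we are done, so let $\rho\geq2$.

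Suppose $v(y_i)<v(y_j)$. Let $y'$ be obtained from $y$ by replacing $y_j$ with $y_j/y_i$, and let $\widetilde T$ be the normalization of $T[y_j/y_i]$. The localization of $\widetilde T$ at the center of $v$, together with $y'$, has the same properties as $(T,y)$. Moreover,
\begin{equation}\label{mult}
\sum_{\mathfrak n\supseteq(y')}\hs(y';\widetilde T_{\mathfrak n})\leq\hs(y;T),
\end{equation}
where $\mathfrak n$ runs over maximal ideals. Indeed, $T[y_j/y_i]$ is a quotient of $T[Y]/(y_iY-y_j)$. At the ideal $(\fm_T,Y)$, the multiplicity of $y'$ on the latter ring is $\hs(y,Y;T[Y])=\hs(y;T)$. The projection formula now gives \eqref{mult}.

By Perron's algorithm, there is a sequence $(T_m,y^{(m)})$ of such transforms in which every Laurent monomial in $y$ of positive value eventually has nonnegative exponents. After dropping finitely many terms, we may assume that $\hs(y^{(m)};T_m)$ is constant. Then the sum in \eqref{mult} has a single term at each step. Hence any valuation $w$ that dominates $T$ and is positive on $y^{(m)}$ dominates $T_m$. The positivity condition says that $w(y)$ lies in a certain open cone $\sigma_m\subset\RR^\rho_{>0}$.

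We claim that the normal local ring $T_\infty=\bigcup T_m$ is the valuation ring of $v$. If not, some $g\in K$ satisfies $g,g^{-1}\notin T_\infty$. By Seidenberg's lemma \cite{Sei}, the closed fiber of $T_\infty[g]$ over $T_\infty$ is then a polynomial ring. So some valuation ring of $K$ dominates $T_\infty$ and has residue field transcendental over $k_v$. The $y_i$ have independent values for it, since each nontrivial Laurent monomial or its inverse lies in the maximal ideal of $T_\infty$. This contradicts Abhyankar's inequality for $T$.

Let $0\neq f\in T$ and write $v(f)=v(y^\alpha)$ with $\alpha\in\ZZ^\rho$. We show that $\alpha\geq0$. The element $f/y^\alpha$ is a unit in some $T_m$. Thus $w(f)=\langle\alpha,w(y)\rangle$ whenever $w$ dominates $T$ and $w(y)\in\sigma_m$.

For a lattice point $a\in\sigma_m$ and a sufficiently divisible $M$, consider the parameter ideal $I_a=(y_1^{M/a_1},\dots,y_\rho^{M/a_\rho})$. Each of its Rees valuations takes the same value on all generators, and so satisfies $w(y)=a$ after scaling. Hence $f^M$ is integral over $I_a^{\langle\alpha,a\rangle}$. If $a'\geq a$ is another lattice point of $\sigma_m$, evaluating at a Rees valuation of $I_{a'}$ gives $\langle\alpha,a'\rangle\geq\langle\alpha,a\rangle$. For $a$ far from the boundary of $\sigma_m$, the difference $a'-a$ can be any coordinate vector. So $\alpha\geq0$.

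It follows that $\gr_vT=k_v[\bar y_1,\dots,\bar y_\rho]$. Writing $\fa_t$ for the valuation ideals in $T$, we get $\fm_T\subseteq(y)+\fa_t$ for all $t$. The colength of $\fa_t$ grows like $t^\rho$, so the ideals $\fa_t\widehat T$ have zero intersection in the domain $\widehat T$. By Chevalley's lemma, $\fa_t\subseteq\fm_T^2$ for large $t$. Thus $\fm_T=(y)$ and $T$ is regular. Since the values of the $y_i$ are independent, $v$ is monomial in $y$.
\end{proof}

\end{document}
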